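\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A maximum principle proof of the classification of compact four-manifolds with positive isotropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Chen, Tang and Zhu which classifies compact four-manifolds with positive isotropic curvature. The estimate $|\nabla\Rm|\le CR^{3/2}$ is derived directly from the maximum principle. It implies that, once all necks have been cut, the Ricci flow exists for a definite time on every nonspherical component. The proof uses no noncollapsing theorem, ancient solutions, canonical neighborhoods or standard solution.
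\end{abstract}

\section{Introduction}

A Riemannian manifold has \emph{positive isotropic curvature} (PIC) if
$$R_{1313}+R_{1414}+R_{2323}+R_{2424}>2R_{1234}$$
in every orthonormal four-frame. This condition is due to Micallef and Moore \cite{MM}, who showed that a closed simply connected manifold satisfying it is homeomorphic to a sphere. Hamilton \cite{Ha97} introduced the Ricci flow with surgery to study four-manifolds with PIC which contain no essential incompressible space form. Chen and Zhu \cite{CZ} completed his argument by the methods of Perelman \cite{P1,P2}. Chen, Tang and Zhu \cite{CTZ} then removed the topological hypothesis.

\medskip
\noindent\textbf{Main Theorem (Chen--Tang--Zhu).} \textit{A closed connected four-manifold carries a metric with PIC if and only if it is diffeomorphic to a connected sum of finitely many manifolds, each of which is $\Sp^4$, $\RR\mathbb{P}^4$, or a quotient $(\Sp^3\times\RR)/G$ by a discrete group of isometries of the round cylinder acting freely and cocompactly.}
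\medskip

As shown in \cite{CTZ}, it follows that these manifolds have virtually free fundamental groups and carry conformally flat metrics of positive scalar curvature.

The proof in \cite{CTZ} extends the whole construction of \cite{CZ} to orbifolds. That construction needs the structure theory of ancient $\kappa$-solutions, the canonical neighborhood theorem, the standard solution, and an induction which carries noncollapsing and canonical neighborhoods through surgeries of increasing accuracy. The later work on Ricci flow with surgery under PIC, on general orbifolds \cite{Hu1} and in higher dimensions \cite{Br,Hu2,BT}, follows the same plan. Our purpose is to prove the Main Theorem without these tools. They are replaced by two observations, which to our knowledge are new.

The first is a gradient estimate. We show that at high curvature the largest Ricci eigenvalue is at most slightly more than $R/3$. On this range there is a positive function of the Ricci tensor, homogeneous of degree $3/2$, which is concave in the directions allowed by the contracted Bianchi identity. It is the Legendre transform of a cubic polynomial. Comparing $|\nabla\Rm|$ with it gives $|\nabla\Rm|\le CR^{3/2}$. Hence all our a priori estimates are pointwise inequalities on a single time slice, and it is easy to see that surgery preserves them.

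The second is a lower bound for the existence time. Fix a small $\theta>0$ and consider the set $\{Rt=\theta\}$ in spacetime. If the curvature there stays away from that of the cylinder, the maximum principle on $\{Rt\ge\theta\}$ shows that the space is spherical. Otherwise, if the singular time is small, the strong maximum principle finds a long cylindrical region already at $t=0$. We may therefore cut a maximal family of disjoint necks, flow for a fixed time, and repeat. No limit is ever taken across a surgery time.

Several ideas are borrowed. The evolution inequalities for the curvature, the conformal shape of the surgery, and the use of constant mean curvature spheres are Hamilton's \cite{Ha86,Ha97}. Our estimates (P1)--(P3) are variants of his. Basing surgery on a gradient estimate obtained from the maximum principle is the strategy of Huisken and Sinestrari \cite{HS} for mean curvature flow, and the use of the Bianchi identity in such estimates goes back to \cite{Ha82}. Surgery before the singular time appears in \cite{Ha97,BBB}. The use of orbifold caps and the final topological argument follow \cite{CTZ}. We prove what we need of all this; the results that we quote are listed in Section 2.

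Section 2 also states the decomposition theorem, Theorem \ref{decomp}. Section 3 contains the curvature estimates, and Section 4 proves Theorem \ref{decomp}. The Main Theorem is deduced in Section 5. The appendix shows how to find an embedded neck in a region of almost cylindrical curvature.

\section{Orbifold connected sums}

By an \emph{orbifold} we mean a closed smooth effective four-orbifold with isolated singularities. It need not be connected or orientable. It is \emph{spherical} if it is diffeomorphic to $\Sp^4/\Gamma$ for a finite group $\Gamma\subset O(5)$.

A \emph{space form} in an orbifold $X$ is a two-sided embedded hypersurface in the regular part which is diffeomorphic to $\Sp^3/\Gamma$, where $\Gamma\subset O(4)$ is finite and acts freely. To \emph{cut} $X$ along it is to split $X$ open and attach a cone $\mathbb{B}^4/\Gamma$ to each of the two boundary components. For example, cutting $(\Sp^3/\Gamma)\times\Sp^1$ along a fiber gives $\Sp^4/\Gamma$. The inverse operation is the orbifold connected sum of \cite{CTZ}.

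We define \emph{decomposable} orbifolds recursively. Spherical orbifolds are decomposable, and so is a connected orbifold which has a cut leaving only decomposable components.

\begin{theorem}\label{decomp}
Every connected orbifold with PIC is decomposable.
\end{theorem}

Besides the weak and strong maximum principles, we use the following results.

\begin{enumerate}
\item[(I)] The Ricci flow on an orbifold exists for a short time, and continues as long as the curvature is bounded \cite{Ha82,KL}.
\item[(II)] If a Ricci flow satisfies $|\Rm|\le1$ on $B\times[0,t]$, where $B$ is a relatively compact ball of radius $\rho$ at time $0$, then $|\nabla^j\Rm|\le C(j,\rho,t)$ at the center at time $t$ \cite{Shi}.
\item[(III)] A connected orbifold with positive curvature operator is spherical. This is \cite{Ha86}; for orbifolds see \cite[Theorem 1 and the remarks following it]{BW}.
\item[(IV)] Diffeomorphic closed three-manifolds of constant curvature $1$ are isometric, and every diffeomorphism between them is isotopic to an isometry; see \cite{Mc}. In particular a cut does not depend on the attaching maps.
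\item[(V)] A connected sum of closed manifolds with PIC has a metric with PIC \cite{MW}.
\end{enumerate}

If the curvature is bounded on a ball about $x$, then $\exp_x$ is a local diffeomorphism on a ball of definite size in the tangent space of a chart at $x$. We apply (II) and the Arzel\`a--Ascoli theorem after pulling back to this ball, and call the resulting limits \emph{local limits}. This standard device needs no bound on the injectivity radius.

Normalize the curvature operator so that $\Rm=I$ on the unit sphere. Relative to $\Lambda^2=\Lambda^2_+\oplus\Lambda^2_-$ write
$$\Rm=\begin{pmatrix}\mathsf A&\mathsf B\\ \mathsf B^t&\mathsf C\end{pmatrix},\qquad \tr\mathsf A=\tr\mathsf C=R/4.$$
Let $a_1\le a_2\le a_3$ and $c_1\le c_2\le c_3$ be the eigenvalues of $\mathsf A$ and $\mathsf C$, and let $0\le b_1\le b_2\le b_3$ be the singular values of $\mathsf B$. PIC means that $a_1+a_2>0$ and $c_1+c_2>0$. All our conditions are symmetric in $\mathsf A$ and $\mathsf C$, so no orientation is needed. Let $e_1,\dots,e_4$ be an orthonormal eigenframe of $\Ric$ with eigenvalues $r_1,\dots,r_4$, of which $r=r_1$ is the largest. Let $k_{ij}$ be the sectional curvature of $e_i\wedge e_j$.

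Put $\Box=\frac12(\partial_t-\Delta)$. In evolving orthonormal frames the Ricci flow satisfies \cite{Ha86}
$$\Box\mathsf A=\mathsf A^2+2\mathsf A^\#+\mathsf B\mathsf B^t,\qquad \Box\mathsf B=\mathsf A\mathsf B+\mathsf B\mathsf C+2\mathsf B^\#,$$
and the analogous equation for $\mathsf C$, where $\#$ denotes the cofactor matrix (up to sign, for $\mathsf B$). Evaluating on eigenvectors and singular vectors gives
\begin{equation}\label{ev}
\begin{aligned}
\Box a_1&\ge a_1^2+b_1^2+2a_2a_3,\\
\Box(a_1+a_2)&\ge a_1^2+a_2^2+b_1^2+b_2^2+2(a_1+a_2)a_3,\\
\Box b_3&\le b_3(a_3+c_3)+2b_1b_2,\\
\Box(b_2+b_3)&\le b_2(a_2+c_2)+b_3(a_3+c_3)+2b_1(b_2+b_3),
\end{aligned}
\end{equation}
and likewise for the $c_i$. Also
\begin{equation}\label{evR}
\Box R=|\Ric|^2=\tfrac14R^2+4|\mathsf B|^2,\qquad \Box r\le\sum_{j=2}^4k_{1j}r_j .
\end{equation}
Differential inequalities for nonsmooth functions are meant in the barrier sense. To show that an inequality $u<0$ is preserved, it suffices to show that $\Box u<0$ at a \emph{contact point}, that is, at a zero of $u$ at the first time when there is one.

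\section{Curvature estimates on orbifolds}

Fix an orbifold with a PIC metric $g_0$, scaled so that $R\ge1$. The letters $c$ and $C$ denote positive constants which depend only on $g_0$ and on the constants already chosen.

\subsection{Pinching}

For $0<\mu\le1$ put
$$\alpha_\mu=a_1+\mu a_2,\quad \gamma_\mu=c_1+\mu c_2,\quad w_\mu=\sqrt{(\alpha_\mu)_+(\gamma_\mu)_+},\quad z_\mu=b_3+\mu b_2,$$
and let $m=a_3+c_3+2b_1$. Combining the inequalities \eqref{ev} with weights $1-\mu$ and $\mu$ gives
$$\Box\alpha_\mu\ge2(a_3+b_1)\alpha_\mu+E_a,\qquad \Box\gamma_\mu\ge2(c_3+b_1)\gamma_\mu+E_c,\qquad \Box z_\mu\le mz_\mu-E_b,$$
where
\begin{align*}
E_a&=(a_1-b_1)^2+\mu(a_2-b_2)^2+2\mu a_2(b_2-b_1)+2(1-\mu)a_3(a_2-a_1),\\
E_b&=\mu b_2(a_3-a_2+c_3-c_2)+2(1-\mu)b_1(b_3-b_2),
\end{align*}
and $E_c$ is $E_a$ with $c_i$ in place of $a_i$. Under PIC every term in these expressions is nonnegative. Since the geometric mean is concave, wherever $\alpha_\mu,\gamma_\mu>0$ we have
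\begin{equation}\label{wz}
\Box w_\mu\ge mw_\mu+\frac{w_\mu}2\Big(\frac{E_a}{\alpha_\mu}+\frac{E_c}{\gamma_\mu}\Big),\qquad \Box z_\mu\le mz_\mu-E_b .
\end{equation}
We use $\mu=1$ and one small value of $\mu$. For the small value we omit the subscript.

\begin{proposition}\label{pinch}
There are constants $\Lambda\ge2$, $\Lambda'\ge7$, $\lambda\in(0,\frac1{12})$, $\mu,\nu\in(0,1)$ and $K_1,K_3>0$, and a continuous nondecreasing function $\varphi$ with $\varphi(w)>w$ and $\lim_{w\to\infty}\varphi(w)/w=1$, such that the following system holds for $g_0$ and is preserved by the Ricci flow on every orbifold:
\begin{align*}
&R\ge1,\quad \alpha_1,\gamma_1>0,\quad z_1<\Lambda w_1,\quad R<\Lambda'w_1,\tag{P1}\\
&\min(a_1,c_1)>\lambda R-K_1,\tag{P2}\\
&z<\varphi(w),\tag{P3}\\
&r<0.334R+K_3R^{1-\nu}.\tag{P4}
\end{align*}
\end{proposition}

\begin{proof}
Each of $\Lambda,\Lambda',K_1,K_2,K_3$ below can be taken arbitrarily large when it is chosen. So we may always assume that the inequality in question holds for $g_0$.

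\emph{Step 1: (P1).} The inequalities $R\ge1$ and $\alpha_1,\gamma_1>0$ are preserved by \eqref{ev} and \eqref{evR}. So is $z_1<\Lambda w_1$, since $\Box(z_1-\Lambda w_1)\le m(z_1-\Lambda w_1)$. At a contact point for the last inequality we may assume $\alpha_1\le w_1$. Then $a_3\ge R/4-w_1$ and $c_3\ge R/12$, so $m\ge R/3-w_1$. Hence
$$\Box(R-\Lambda'w_1)\le\tfrac14R^2+12\Lambda^2w_1^2-(\tfrac13R-w_1)R,$$
which is negative for large $\Lambda'$, as $w_1=R/\Lambda'$. Since $\alpha_1,\gamma_1\le R/6$, (P1) implies
\begin{equation}\label{unif}
a_2,c_2\ge cR,\qquad |\Rm|\le CR,\qquad 0<m\le CR .
\end{equation}

\emph{Step 2: (P2).} By \eqref{unif}, $\Box a_1\ge2a_2a_3>\lambda\Box R$ for small $\lambda$, and likewise for $c_1$. So (P2) is preserved. Put $R_1=2K_1/\lambda$. Where $R\ge R_1$ we have $a_1,c_1\ge\lambda R/2$.

\emph{Step 3: (P3).} Let $\mu\in(0,1)$; it will be fixed in Step 4 in terms of \eqref{unif} alone. Let $\omega$ be the difference between the largest and the smallest of the nine numbers $a_i,b_i,c_i$. Let $\omega'$ be the same difference for the six numbers with $i\le2$. Wherever \eqref{unif} holds and $a_1,c_1\ge\lambda R/2$, we claim that
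\begin{equation}\label{osc}
\begin{gathered}
w-z\le2\omega',\qquad |w-z|\le2\omega,\qquad \Box w\ge mw+c\,\omega'^2,\\
\Box\big(z-(1+\sigma)w\big)\le m\big(z-(1+\sigma)w\big)-c\,\omega^2\quad\text{for all }\sigma\ge0 .
\end{gathered}
\end{equation}
The first two inequalities are immediate. For the others, note that $\alpha,\gamma,w$ are comparable to $R$. The first three terms of $E_a$ and $E_c$ give $E_a+E_c\ge c\,\omega'^2$. If $b_1\le a_2/2$, then $\omega'\ge a_2/2\ge c\,\omega$. If $b_1\ge a_2/2$, then $E_b$ controls the squares of $a_3-a_2$, $b_3-b_2$ and $c_3-c_2$. In both cases $E_a+E_b+E_c\ge c\,\omega^2$, and \eqref{osc} follows from \eqref{wz}.

Define
$$\varphi(w)=\inf_{\sigma>0}\big[(1+\sigma)w+K_2e^{N/\sigma}\big],$$
with $K_2$ so large that $z<K_2$ wherever $R\le R_1$. This function has the stated properties. At a contact point for (P3) we have $R>R_1$, and the infimum is attained at a $\sigma$ for which $K_2e^{N/\sigma}=\sigma^2w/N$. Fix this $\sigma$. The function $u=z-(1+\sigma)w$ attains its maximum up to that time at the contact point. There $u=\sigma^2w/N$ and $2\omega\ge z-w\ge\sigma w$. Thus
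$$\Box u\le(C/N-c)\,\sigma^2w^2,$$
with $c$ and $C$ independent of $N$, $K_2$ and $\sigma$. This is negative for large $N$.

\emph{Step 4: (P4).} We first show that a curvature operator with $R>0$ and $b_3\le(a_1+c_1)/2$ satisfies
\begin{equation}\label{ric}
\sum_{j=2}^4k_{1j}r_j-\frac rR|\Ric|^2\le r\Big(\frac R3-r\Big).
\end{equation}
Scale so that $R=12$, and write $b=b_3$. For $\{j,k,l\}=\{2,3,4\}$ put
$$p_j=\tfrac12(k_{1j}+k_{kl}),\qquad q_j=\tfrac12(k_{1j}-k_{kl}),\qquad \beta=\textstyle\sum q_j .$$
In the bases $(e_1\wedge e_j\pm e_k\wedge e_l)/\sqrt2$, the $p_j$ and $q_j$ are the diagonal entries of $(\mathsf A+\mathsf C)/2$ and of $\mathsf B$. Hence $|q_j|\le b\le p_j$ and $\sum p_j=3$, so $|\beta|\le3$. Moreover
$$k_{1j}=p_j+q_j,\quad r=3+\beta,\quad r_j=3-\beta+2q_j,\quad |\Ric|^2=36+4|q|^2 .$$
The left side of \eqref{ric} therefore equals
$$-\beta(3+\beta)+2\sum p_jq_j+(1-\beta/3)|q|^2 .$$
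We have $|q|^2\le3b^2$, and $\sum(p_j-b)(b-q_j)\ge0$ gives $\sum p_jq_j\le b(3+\beta)-3b^2$. So the left side is at most $(3+\beta)(2b-b^2-\beta)\le(3+\beta)(1-\beta)$. This proves \eqref{ric}.

Now return to the flow. By (P3), as $R\to\infty$,
$$b_3\le w+o(R)\le\tfrac12(a_1+c_1)+\tfrac14\mu R+o(R).$$
So for large $R$ we can apply \eqref{ric} to $\Rm+\mu RI$, which has the same Ricci eigenframe. Thus \eqref{ric} holds for $\Rm$ up to an error $C\mu R^2$, where $C$ depends only on \eqref{unif}. Fix $\mu$ with $C\mu\le10^{-4}$. If $r\ge0.334R$, then $r(R/3-r)\le-2\cdot10^{-4}R^2$. Hence, for large $R$,
$$\Box r\le\frac rR|\Ric|^2-10^{-4}R^2 .$$
At a contact point for (P4) we have $K_3R^{-\nu}=r/R-0.334\le C$. So, for given $\nu$, $R$ is as large as we like if $K_3$ is large. Since $\Box R^{1-\nu}\ge(1-\nu)R^{-\nu}|\Ric|^2$, we find
$$\Box(r-0.334R-K_3R^{1-\nu})\le\nu K_3R^{-\nu}|\Ric|^2-10^{-4}R^2\le(C\nu-10^{-4})R^2 .$$
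Choose $\nu$ small and then $K_3$ large.
\end{proof}

\subsection{Derivative estimates}

For a symmetric $4\times4$ matrix $Z$, let $Z_{\max}$ and $Z_{\min}$ be its extreme eigenvalues. Let $\mathcal U$ be the open cone $\{\tr Z>2.38\,Z_{\max}\}$. On $\mathcal U$ both $Z_{\max}$ and $\tr Z$ are positive.

\begin{lemma}\label{alg}
There is a smooth positive $O(4)$-invariant function $\Psi$ on $\mathcal U$, homogeneous of degree $3/2$, such that $\sum_kD^2\Psi(T_k,T_k)<0$ for every nonzero quadruple $(T_1,\dots,T_4)$ of symmetric matrices satisfying
\begin{equation}\label{bianchi}
\sum_kT_ke_k=\frac34\sum_k(\tr T_k)\,e_k .
\end{equation}
\end{lemma}

\begin{proof}
Put $\kappa=4.9$ and $P(S)=\frac13\big(\kappa^{-1}(\tr S)^3-\tr S^3\big)$. Given $Z\in\mathcal U$, we first solve
\begin{equation}\label{leg}
Z=\nabla P(S)=\kappa^{-1}(\tr S)^2I-S^2
\end{equation}
with $S$ positive definite. Let $Z_i$ be the eigenvalues of $Z$, and put $d=\sum(1-Z_i/Z_{\max})$, so that $d<1.62$. The function $h(y)=\sum\sqrt{1-yZ_i}$ is concave on $[0,1/Z_{\max}]$, with $h(0)=4$ and $h'(0)<0$. At the right endpoint one term vanishes, so there $h\le\sqrt{3d}<\sqrt\kappa$. Hence $h(y)=\sqrt\kappa$ at a unique interior point $y$, which depends smoothly on $Z$. The matrix $S=(y^{-1}I-Z)^{1/2}$ has $\tr S=\sqrt{\kappa/y}$, and so it solves \eqref{leg}.

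We have $yS_{\max}^2=1-yZ_{\min}\le\max(1,d)<1.62$. Therefore
$$\langle S,Z\rangle=Z_{\max}\tr S-\langle S,Z_{\max}I-Z\rangle\ge Z_{\max}(\tr S-d\,S_{\max})>0,$$
because $1.62^3<\kappa$. Define
$$\Psi(Z)=\langle S,Z\rangle-P(S)=\tfrac23\langle S,Z\rangle .$$
This function is smooth, positive, invariant and homogeneous of degree $3/2$. By \eqref{leg}, $\nabla\Psi=S$. So the Hessian of $\Psi$ is $H^{-1}$, where $H$ is the Hessian of $P$ at $S$:
$$\langle HY,Y\rangle=2\kappa^{-1}(\tr S)(\tr Y)^2-2\tr(SY^2).$$
This form is negative definite on traceless matrices, and $\langle HS,S\rangle=2\langle S,Z\rangle>0$. So it has signature $(1,9)$, and the form $\mathcal Q(Y)=\sum_k\langle HY_k,Y_k\rangle$ on quadruples has signature $(4,36)$.

For $\xi\in\RR^4$ let
$$Y^\xi_k=\tfrac12(e_k\otimes\xi+\xi\otimes e_k)-\tfrac34\xi_kI .$$
Then $\sum_k(\tr Y_k^\xi)^2=4|\xi|^2$, and
$$\sum_k(Y_k^\xi)^2=\tfrac14\big(|\xi|^2I+6\,\xi\otimes\xi\big)-\tfrac32\,\xi\otimes\xi+\tfrac9{16}|\xi|^2I=\tfrac{13}{16}|\xi|^2I .$$
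Thus $\mathcal Q(Y^\xi)=2(\tr S)\big(\frac4\kappa-\frac{13}{16}\big)|\xi|^2$, which is positive for $\xi\ne0$ since $13\kappa<64$. The $Y^\xi$ form a positive definite subspace of dimension four, so $\mathcal Q$ is negative definite on its $\mathcal Q$-orthogonal complement. Condition \eqref{bianchi} says that $\sum_k\langle T_k,Y_k^\xi\rangle=0$ for all $\xi$. This means that $V=(H^{-1}T_k)_k$ lies in that complement. Hence $\sum_kD^2\Psi(T_k,T_k)=\mathcal Q(V)<0$.
\end{proof}

Consider a flow satisfying (P1)--(P4). By (P4), $r\le0.335R+K$ for some constant $K>0$. Put
$$Z=\Ric-\tfrac18Rg+2Kg .$$
Then $\tr Z=R/2+8K$ is comparable to $R$, and $Z_{\max}\le0.21R+3K\le0.42\tr Z$. Since $2.38\cdot0.42<1$, the matrix $Z/\tr Z$ stays in a compact subset of $\mathcal U$. The contracted Bianchi identity gives $\operatorname{div}Z=\frac38\nabla R=\frac34\nabla\tr Z$, which is \eqref{bianchi} for $T_k=\nabla_kZ$. Also $|\Box Z|\le CR^2$. By Lemma \ref{alg} and compactness,
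$$\Box\Psi(Z)=D\Psi(\Box Z)-\tfrac12\sum_kD^2\Psi(\nabla_kZ,\nabla_kZ)\ge cR^{-1/2}|\nabla R|^2-CR^{5/2}.$$
On the other hand, $\Box|\Rm|^2\le-|\nabla\Rm|^2+CR^3$ and Young's inequality give
$$\Box\big(R^{-1/2}|\Rm|^2\big)\le-\tfrac12R^{-1/2}|\nabla\Rm|^2+CR^{-1/2}|\nabla R|^2+CR^{5/2}.$$
So for a small fixed $\zeta>0$, the function $F=\Psi(Z)-\zeta R^{-1/2}|\Rm|^2$ satisfies
\begin{equation}\label{F}
cR^{3/2}\le F\le CR^{3/2},\qquad \Box F\ge cR^{-1/2}|\nabla\Rm|^2-CR^{5/2}.
\end{equation}

\begin{proposition}\label{deriv}
Let $C_*>0$ be given. There are constants $D_1,D_2,D_3$ such that, in the presence of (P1)--(P4), the inequalities
\begin{equation*}
|\nabla\Rm|<D_1F,\qquad \frac{|\nabla^2\Rm|^2}{R^3}+D_2\frac{|\nabla\Rm|^2}{R^2}<D_3R\tag{D}
\end{equation*}
are preserved by the Ricci flow. They hold for $g_0$, and at every point where $|\nabla^j\Rm|\le C_*R^{1+j/2}$ for $j=1,2$.
\end{proposition}

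\begin{proof}
Recall that $\Box\nabla^j\Rm=\sum_{i=0}^j\nabla^i\Rm*\nabla^{j-i}\Rm$ \cite{Ha82}. In particular $\Box|\nabla\Rm|\le CR|\nabla\Rm|$ where $\nabla\Rm\neq0$. At a contact point for the first inequality, \eqref{F} gives
$$\Box(|\nabla\Rm|-D_1F)\le(CD_1-cD_1^3)R^{5/2},$$
which is negative for all large $D_1$.

Now put $u_j=|\nabla^j\Rm|^2/R^{j+1}$. Using $|\nabla\Rm|\le CR^{3/2}$, and absorbing the cross terms by Young's inequality, we obtain
$$\Box u_1\le-\tfrac12Ru_2+CR^2,\qquad \Box u_2\le CRu_2+CR^2 .$$
So $\Box(u_2+D_2u_1)\le CR^2$ for a suitable $D_2$. Since $\Box R\ge R^2/4$, the second inequality is preserved for all large $D_3$. The last assertion holds if $D_1$, and then $D_3$, are taken large enough.
\end{proof}

We take for $C_*$ the absolute constant of Section 4.1. We call a metric \emph{admissible} if it satisfies (P1)--(P4) and (D). Along a flow with admissible initial metric,
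\begin{equation}\label{grad}
|\nabla\Rm|\le CR^{3/2},\qquad |\nabla^2\Rm|+|\partial_t\Rm|\le CR^2 .
\end{equation}
Integrating these bounds gives a constant $\theta>0$ such that, for every $(x,t)$ and $Q=R(x,t)$,
\begin{equation}\label{parab}
Q/2\le R\le2Q\quad\text{on}\quad B_t\big(x,\sqrt{\theta/Q}\,\big)\times\big[\max(0,t-\theta/Q),\,t\big].
\end{equation}
By (II) there are then constants $L_j$ such that
\begin{equation}\label{shi}
|\nabla^j\Rm|\le L_jR^{1+j/2}\quad\text{for all $j\ge1$, wherever }Rt\ge\theta/4 .
\end{equation}

\section{Solutions with surgery}

\subsection{Surgery on a neck}

Let $\bar g=ds^2+g_{\Sp^3}$ be the cylinder of radius one. Its scalar curvature is $6$.

\begin{definition}
A \emph{$\delta$-neck} is an open set identified with $(\Sp^3/\Gamma)\times(-4,4)$, where $\Gamma\subset O(4)$ is finite and acts freely, on which a constant multiple of the metric is $\delta$-close to $\bar g$ in $C^4$.
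\end{definition}

Fix a smooth function $\psi$ with $\psi=0$ for $s\le0$, $\psi=e^{-1/s}$ for small $s>0$, $0<\psi'\le1$ for $s>0$, and $\psi'=1$ for $s\ge2$. Define $f$ by $f(0)=0$ and $f'=\tanh\psi$. The \emph{model} metric $e^{-2f}\bar g$ has radial and tangential sectional curvatures
$$k_1=e^{2f}f'',\qquad k_2=e^{2f}(1-f'^2).$$
They satisfy $k_1=\psi'k_2$ and $k_2'=2f'(k_2-k_1)\ge0$. So $0\le k_1\le k_2$ and $k_2\ge1$. For $s\ge2$ the model is a punctured round ball, and we add its center. On the model,
\begin{equation}\label{model}
a_i=c_i=\frac{k_1+k_2}2=\frac R{12},\qquad b_i=\frac{k_2-k_1}2,\qquad r=k_1+2k_2\le\frac R3 .
\end{equation}

Given a $\delta$-neck, scale its metric $g$ to be close to $\bar g$ and split it along the central slice. Parametrize each half by $s\in(-1,3]$, with $s=3$ at the central slice. Replace the half by $(\Sp^3/\Gamma)\times(-1,\infty)$ with the metric
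$$\tilde g=e^{-2f}\big(\chi g+(1-\chi)\bar g\big),$$
where $\chi(s)$ is a fixed cutoff function, equal to $1$ for $s\le1$ and to $0$ for $s\ge2$. Add the cone point and scale back. We call the two new pieces \emph{caps}. Topologically this \emph{surgery} is a cut.

For small $\delta$ the caps are $C^4$-close to the model, up to scale and quotient. So there is an absolute constant $C_*$ with the following two properties. First, $|\nabla^j\Rm|\le C_*R^{1+j/2}$ on the caps for $j=1,2$. Second, each point $y$ of a cap is within distance $C_*R(y)^{-1/2}$ of a point of constant sectional curvature.

\begin{lemma}\label{surg}
If $\delta$ is small enough, surgery on a $\delta$-neck of any size preserves admissibility and does not decrease $\min R$.
\end{lemma}

\begin{proof}
By \eqref{model}, the scale invariant inequalities
$$\min(a_1,c_1)>\lambda R,\qquad z_1<\Lambda w_1,\qquad R<\Lambda'w_1,\qquad r<0.334R$$
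hold on the model with a uniform margin. So they hold on the caps. In view of Proposition \ref{deriv}, it remains to check (P3) and the assertion about $R$. Nothing changes for $s\le0$.

For $0<s\le s_1\le1$ we have $\tilde g=e^{-2f}g$. Let $\Pi$ be the projection onto the two-forms divisible by $ds$. Then $\Rm=I-\Pi+O(\delta)$, and in corresponding orthonormal frames the formula for a conformal change reads
$$\widetilde\Rm=e^{2f}\big(\Rm+f''\Pi+O(f'+\delta f'')\big).$$
Since $f$ and $f'$ are $o(f'')$ as $s\to0$, this becomes
$$\widetilde\Rm=(1-f'')\Rm+f''(I+\mathcal E),$$
where $\mathcal E\to0$ as $s_1,\delta\to0$. The values of $(R,\alpha,\gamma,z)$ are close to $(6,\frac{1+\mu}2,\frac{1+\mu}2,\frac{1+\mu}2)$ at $\Rm$, and close to $(12,1+\mu,1+\mu,0)$ at $I+\mathcal E$. As functions of the curvature operator, $R$ is linear, $\alpha$ and $\gamma$ are concave, and $z$ is convex. So for small $s_1$ and $\delta$ the surgery does not decrease $R$ or $w$, and does not increase $z$. This conclusion is scale invariant, and it gives (P3) because $\varphi$ is nondecreasing. Fix such an $s_1$.

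For $s\ge s_1$ the model has $k_1\ge c$, hence $z\le w-c$ and $R\ge6+c$. So for small $\delta$ this part of the cap satisfies $z<w$, and its scalar curvature exceeds that of every point of the neck.
\end{proof}

We fix such a $\delta$ for the rest of the paper, and call a $\delta$-neck simply a \emph{neck}.

\subsection{A lower bound for the existence time}

\begin{lemma}\label{round}
Consider an admissible flow on a connected orbifold $X$, with maximal interval $[0,T)$ and $T\le\theta/R_1$. If the supremum of $z/w$ over $\{Rt=\theta\}$ is less than $1$, then $X$ is spherical.
\end{lemma}

\begin{proof}
Choose $\eta\in(0,1)$ such that $u=z-(1-\eta)w$ is negative on $\{Rt=\theta\}$. The set $\Omega=\{Rt\ge\theta\}$ does not meet $t=0$. On it $R\ge R_1$, so $\Box u\le mu$ by \eqref{wz}. The maximum principle gives $u\le0$ on $\Omega$.

By \eqref{osc}, it follows that $\omega'\ge\eta w/2$ and $\Box w\ge(m+c\eta^2R)w$ on $\Omega$. Since $m\le CR$, for a small $\sigma>0$ we get
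$$\Box w^{1-\sigma}\ge(1-\sigma)w^{-\sigma}\Box w\ge mw^{1-\sigma}.$$
The curvature is bounded on the parabolic boundary of $\Omega\cap\{t\ge T/2\}$. So $z\le Lw^{1-\sigma}$ there for some $L$, and by the maximum principle the same holds throughout this set. The set contains all points of sufficiently large curvature.

Hence, as $R\to\infty$, the traceless Ricci tensor satisfies $|\Ric^\circ|=o(R)$, and (P2) gives $\Rm\ge\frac\lambda4RI$. By \eqref{grad}, \eqref{parab} and Taylor's formula along geodesics, $|\nabla\Ric^\circ|=o(R^{3/2})$. Since $\operatorname{div}\Ric^\circ=\frac14\nabla R$, also $|\nabla R|=o(R^{3/2})$.

Take points $(x_i,t_i)$ with $Q_i=R(x_i,t_i)\to\infty$. For each fixed $\rho$, we have $R/Q_i\to1$ uniformly on $B_{t_i}(x_i,\rho Q_i^{-1/2})$. So $\Rm\ge\frac\lambda8Q_iI$ on this ball for large $i$. If $\rho$ is large, Myers' argument shows that the ball is all of $X$. Now apply (III).
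\end{proof}

Let $\mathcal C$ be the $O(4)$-orbit of the curvature operator of the round cylinder with scalar curvature $1$.

\begin{definition}
A point $x$ is \emph{$\varepsilon$-cylindrical} if $R(x)^{-1}\Rm$ is within $\varepsilon$ of $\mathcal C$ at every point of $B(x,\varepsilon^{-1}R(x)^{-1/2})$.
\end{definition}

\begin{proposition}\label{life}
Given $\varepsilon>0$, every sufficiently small $\tau>0$ has the following property. Let $X$ be a connected nonspherical orbifold with an admissible metric. If $X$ has no $\varepsilon$-cylindrical point with $R\ge\theta/(2\tau)$, then its Ricci flow exists on $[0,\tau]$.
\end{proposition}

\begin{proof}
Otherwise there are counterexamples $X_i$ with singular times $T_i\le\tau_i\to0$. By Lemma \ref{round} there are points $(x_i,t_i)$ at which $Rt=\theta$ and $z/w\ge1-1/i$. Rescale the flows by the factors $\theta/t_i\to\infty$. Then $t_i$ becomes $\theta$, and $R(x_i,\theta)=1$.

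Call a sequence $y_i\in X_i$ \emph{good} if $R(y_i,\theta)\to1$ and $\liminf(z/w)(y_i,\theta)\ge1$. Thus $(x_i)$ is good. By \eqref{parab} and (II), a good sequence has a subsequence with a smooth local limit on $B\times(0,\theta]$. Here $B$ is a ball at time $\theta$ whose radius $2\rho$ does not depend on the sequence. The limit has $R>0$ and satisfies \eqref{unif} and
$$a_1,c_1\ge\lambda R,\qquad z\le w,\qquad r\le0.334R .$$
Moreover $z=w$ at the center at time $\theta$. By \eqref{osc}, $\Box(w-z)\ge c\,\omega^2$. The strong maximum principle gives $w\equiv z$, and then $\omega\equiv0$.

So the Weyl tensor vanishes and $b_1=b_2=b_3=R/12$. In a Ricci eigenframe $\mathsf B$ is diagonal, with entries $q_j=\pm R/12$. The formulas following \eqref{ric} show that the eigenvalues of $\Ric/R$ are $(0,\frac13,\frac13,\frac13)$ or $(\frac12,\frac16,\frac16,\frac16)$. The bound on $r$ excludes the second case. Thus $\Rm\in R\,\mathcal C$, and locally $\Ric=\frac R3(g-e\otimes e)$ for a unit vector field $e$.

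Evaluate the evolution equation of $\Ric$ on $(e,e)$. The time derivative and the reaction term vanish, so
$$0=(\Delta\Ric)(e,e)=2\sum_k\Ric(\nabla_ke,\nabla_ke).$$
Hence $e$ is parallel, and the contracted Bianchi identity gives $\nabla R=0$. Therefore $\partial_tR=\frac23R^2$, and $R$ equals $\bar R(t)=(1+\frac23(\theta-t))^{-1}$.

This applies to every subsequence. So for each $t\in(0,\theta]$,
\begin{equation}\label{conv}
\operatorname{dist}\big(\Rm(\cdot,t),\bar R(t)\,\mathcal C\big)\to0\quad\text{uniformly on }B_\theta(y_i,\rho).
\end{equation}
The bound on $\partial_t\Rm$ in \eqref{grad} holds down to $t=0$, so \eqref{conv} also holds for $t=0$. Taking $t=\theta$, we see that every sequence of points in $B_\theta(y_i,\rho)$ is good. By induction, \eqref{conv} holds on $B_\theta(x_i,n\rho)$ for every $n$.

On these balls, for large $i$, \eqref{parab} shows that the metrics at times $0$ and $\theta$ are equivalent with a constant independent of $n$. Hence $x_i$ is $\varepsilon$-cylindrical at time $0$ for large $i$. Before rescaling, \eqref{parab} gives $R(x_i,0)\ge\theta/(2t_i)\ge\theta/(2\tau_i)$. This contradicts the hypothesis.
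\end{proof}

\subsection{Decomposing the orbifold}

\begin{proof}[Proof of Theorem \ref{decomp}]
Let $\varepsilon_0$ be given by Proposition \ref{neck} of the appendix, for our $\delta$ and the constants $L_j$ in \eqref{shi}. Decrease it so that every curvature operator within $\varepsilon_0$ of $\mathcal C$ has scalar curvature at least $1/2$ and nonconstant sectional curvature. Choose $\varepsilon$ with $\varepsilon^{-1}>\varepsilon_0^{-1}+2C_*$. Choose $\tau$ as in Proposition \ref{life}, and so small that the flow of $g_0$ exists on $[0,\tau]$.

Suppose that $Y$ is the final slice of an admissible flow on $[0,\tau]$. Remove its decomposable components. In the rest choose a maximal family of disjoint necks. Such a family exists and is finite: the curvature of $Y$ is bounded, so every neck contains a ball of a fixed radius. Perform surgery on all these necks, and call the result $Y'$. It is admissible by Lemma \ref{surg}.

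We claim that $Y'$ has no $\varepsilon$-cylindrical point $x$ with $R(x)\ge\theta/(2\tau)$. Suppose it has one, and let $B=B(x,\varepsilon_0^{-1}R(x)^{-1/2})$. If $B$ met a cap, there would be a point of constant sectional curvature within distance $(\varepsilon_0^{-1}+2C_*)R(x)^{-1/2}$ of $x$, which is impossible. So $B$ is also a ball in $Y$, and it is disjoint from the chosen necks. On $B$ we have $R\tau\ge\theta/4$, so \eqref{shi} holds there. By Proposition \ref{neck}, $B$ contains a neck. This contradicts maximality and proves the claim.

Remove the spherical components of $Y'$. By Proposition \ref{life}, the flow of the remaining components exists for time $\tau$. We restart the clock and repeat the procedure with this flow.

Begin with the flow of $g_0$. Initially $1/\min R\le1$. Since $\partial_tR\ge\Delta R+R^2/2$, this quantity drops by at least $\tau/2$ during each period of flow. It does not increase under surgery or removal of components. So after finitely many steps nothing is left. We have made finitely many cuts and removed only decomposable components. Hence the original orbifold is decomposable.
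\end{proof}

\section{Proof of Main Theorem}

The next lemma is the four-dimensional case of \cite[Lemmas 5.1 and 5.2]{CTZ}. For groups of even order we follow the argument given there. For odd order we use the classical count of the poles of a rotation group.

\begin{lemma}\label{group}
Let $\Gamma\subset O(5)$ be a finite group such that $\Sp^4/\Gamma$ has isolated singularities. Then either $\Gamma\subset\{\pm I\}$, or the points of $\Sp^4$ with nontrivial stabilizer form one antipodal pair.
\end{lemma}

\begin{proof}
The fixed space of an element $g\ne I$ has dimension at most one, and its codimension is even exactly when $\det g=1$. So each nontrivial element of $\Gamma_0=\Gamma\cap SO(5)$ fixes exactly one line, its axis, while the elements outside $\Gamma_0$ fix no nonzero vector. If $\Gamma_0$ is trivial, it follows that $\Gamma\subset\{\pm I\}$. Otherwise let $n=|\Gamma_0|>1$. We must show that all axes coincide.

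Suppose that $n$ is even. Any two involutions in $\Gamma_0$ both equal $-I$ on some three-dimensional subspace, so their product is trivial. Thus there is a unique involution $j$, and every $g\in\Gamma_0$ preserves its axis. If $g$ reversed this axis, then $g^2$ would fix both it and the axis of $g$. Then $g^2=I$ and $g=j$, which is absurd.

Suppose that $n$ is odd. Let $n_1,\dots,n_k\ge3$ be the orders of the stabilizers for the $\Gamma_0$-orbits of points of $\Sp^4$ lying on axes. Counting the pairs $(g,p)$ with $g\ne I$ and $gp=p$ gives
$$2-\frac2n=\sum_{i=1}^k\Big(1-\frac1{n_i}\Big).$$
This forces $k=2$, and then $n_1=n_2=n$.
\end{proof}

So a spherical orbifold without singular points is $\Sp^4$ or $\RR\mathbb P^4$. If it has singular points, removing cones about them leaves a manifold $(\Sp^3\times[-1,1])/\Gamma$ with $\Gamma\subset O(4)\times O(1)$. We give this manifold the metric induced by $\bar g$. When there are two singular points it is $(\Sp^3/\Gamma)\times[-1,1]$. When there is one, it has connected boundary.

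\begin{proof}[Proof of Main Theorem]
The listed summands have conformally flat metrics with $R>0$. For these $a_i=c_i=R/12$, so they have PIC. By (V) so do their connected sums.

For the converse, call an orbifold \emph{standard} if it is an ordinary connected sum, formed at regular points, of spherical orbifolds and closed manifolds $(\Sp^3\times\RR)/G$. A standard orbifold without singular points has the form asserted in the theorem. By Theorem \ref{decomp}, it suffices to prove that a connected orbifold $X$ is standard whenever a cut turns it into an orbifold $X'$ with standard components.

Let $p,q\in X'$ be the two new cone points. We recover $X$ by removing cones about $p$ and $q$ and gluing the boundaries. By the uniqueness of equivariant tubular neighborhoods, we may take the cones to be small and round in any given charts. By (IV), we may take the gluing map to be an isometry.

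Suppose first that $p$ and $q$ are regular. Then $X$ is either the connected sum of the two components of $X'$, or the connected sum of $X'$ with the mapping torus of an isometry of $\Sp^3$. So $X$ is standard.

Suppose now that $p$ and $q$ are singular. They lie in spherical summands, and we may do the gluing on these summands before forming the ordinary connected sums. There are three cases.
\begin{enumerate}
\item[(a)] The points lie in the same summand. The gluing produces the mapping torus of an isometry of $\Sp^3/\Gamma$.
\item[(b)] They lie in different summands, one of which has two singular points. Removing a cone from that summand leaves a cone, so the gluing reproduces the other summand.
\item[(c)] They lie in different summands, each with one singular point. The gluing joins two quotients of $\Sp^3\times[-1,1]$ by an isometry of their boundaries.
\end{enumerate}
In cases (a) and (c) we obtain a closed manifold locally isometric to $\Sp^3\times\RR$, which is therefore of the form $(\Sp^3\times\RR)/G$. So in every case the result is standard. Finally we restore the ordinary connected sums one at a time. Each is a gluing at regular points, which was treated above. Hence $X$ is standard.
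\end{proof}

\section{Appendix}

The following proposition concerns a single metric. It is a version for orbifolds of the neck constructions in \cite[Section C]{Ha97}. It assumes no lower bound on volume.

\begin{proposition}\label{neck}
Given $\delta>0$ and constants $L_1,L_2,\dots$, every sufficiently small $\varepsilon_0>0$ has the following property. Let $x$ be an $\varepsilon_0$-cylindrical point of a connected Riemannian orbifold $X$. Suppose that $|\nabla^j\Rm|\le L_jR^{1+j/2}$ for all $j\ge1$ on $B=B(x,\varepsilon_0^{-1}R(x)^{-1/2})$. Then $B$ contains a $\delta$-neck, or $X$ is decomposable.
\end{proposition}

\begin{proof}
Consider a sequence of counterexamples with $\varepsilon_0\to0$, scaled so that $R(x)=6$. We suppress the index and pass to subsequences freely. Convergence means smooth convergence on compact sets, and maps to $X$ are read in orbifold charts.

\emph{Step 1: Local geometry.} A local limit at points within bounded distance of $x$ has vanishing Weyl tensor and $\Ric=2(g-e\otimes e)$ for a unit vector field $e$. By the second Bianchi identity, its Schouten tensor $\frac12g-e\otimes e$ is a Codazzi tensor. For $U\perp e$ this says that $\nabla_Ue=\langle\nabla_ee,U\rangle e$. The two sides are orthogonal, so both vanish. Thus $e$ and $\Rm$ are parallel.

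Consequently, within bounded distance of $x$, all covariant derivatives of $\Rm$ tend to zero, and the eigenline $\ell$ of the smallest Ricci eigenvalue becomes parallel. Let $y$ be at bounded distance from $x$, and identify $T_yX=\ell^\perp\oplus\ell$ with $\RR^3\times\RR$. By the Jacobi equation, the differential of $\exp_y$, read in radially parallel frames, converges to that of the exponential map of the cylinder. In particular $\exp_y$ is a local diffeomorphism on the ball of radius $3$.

\emph{Step 2: An immersed cylinder.} For $v$ in the unit sphere $\Sp^2\subset\ell_x^\perp$ and $0\le\rho\le\pi$, put $E(\rho,v)=\exp_x((\pi-\rho)v)$. By Step 1, at $\rho=0$ the derivative $\partial_vE$ tends to zero, the unit vector $\partial_\rho E$ becomes orthogonal to $\ell$, and $\nabla_v\partial_\rho E=\nabla_\rho\partial_vE$ becomes an isometric embedding of $T_v\Sp^2$.

Fix $y=E(0,v_0)$. Since $\Sp^2$ is simply connected, $E(0,\cdot)$ lifts through $\exp_y$ to a map into a ball whose radius tends to zero. The geodesics $E(\cdot,v)$ then lift for $0\le\rho\le1$. The lift $\tilde E$ has bounded derivatives of every order, by the Jacobi equation. So it converges to $\rho\,\xi(v)$, where $\xi$ is a local isometry from $\Sp^2$ to the unit sphere of $\ell_y^\perp$. Such a map $\xi$ is the restriction of a linear isometry.

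Using a cutoff function on $\frac13\le\rho\le\frac23$, change $\tilde E$ so that it equals $\rho\,\xi(v)$ for $\rho\le\frac13$. This closes $E$ up to an immersion of $\Sp^3$. Read through $\exp_x$ and $\exp_y$, the immersion converges to the slice $\Sp^3\times\{0\}$ of the cylinder. By the Jacobi equation again, its normal exponential map is a local diffeomorphism
$$\Phi:\Sp^3\times(-1000,1000)\to B\qquad\text{with}\quad\Phi^*g\to\bar g .$$
We give the domain the metric $\Phi^*g$.

\emph{Step 3: A canonical foliation.} The Jacobi operator of a slice of the cylinder is the Laplacian, whose kernel consists of the constants. By the implicit function theorem, a neighborhood of $\Sp^3\times[-900,900]$ is foliated by constant mean curvature spheres, and the foliation converges to the foliation by slices. Moreover, every constant mean curvature graph sufficiently close to one of these slices is a leaf. Let $s$ now denote the signed volume between a leaf and a fixed central leaf, divided by the volume of $\Sp^3$. This function converges to the standard coordinate.

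The isometries of a leaf $\Sigma$ can be made linear as follows. The Laplacian of $\Sigma$ has exactly four eigenvalues near $3$. An $L^2$-orthonormal basis of the sum of their eigenspaces defines a map $\Sigma\to\RR^4$, which is equivariant for an orthogonal representation of the isometry group of $\Sigma$. This map converges to a multiple of the standard embedding. Its radial projection is therefore an equivariant diffeomorphism $\Sigma\to\Sp^3$, and it converges to an isometry.

Suppose that $\Phi(p)=\Phi(q)$ with $|s(p)|,|s(q)|\le50$. An orbifold chart gives a germ of an isometry $h$ with $h(p)=q$ and $\Phi\circ h=\Phi$. Any such germ continues along paths as long as the image stays in the domain of $\Phi$. It preserves $\ell$, so $d(s\circ h)=\pm ds+o(1)$. Hence, along paths of bounded length in $\{|s|<200\}$, the image stays in $\{|s|<400\}$. Loops of bounded length in $\{|s|<200\}$ contract through loops of bounded length, so $h$ extends to this set. We call the extension a \emph{deck map}.

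The image of a leaf under $h$ is an immersed constant mean curvature sphere. It is almost orthogonal to $\ell$, and its second fundamental form tends to zero smoothly. It covers $\Sp^3$ under projection, so it is a graph, and hence a leaf. Since $h$ preserves volume, $s\circ h=\pm s+a$ for a constant $a$.

\emph{Step 4: The quotient.} Suppose first that, for $J=(-10,0)$ or for $J=(0,10)$, every deck map which takes some point of $\{s\in J\}$ into $\{s\in J\}$ satisfies $s\circ h=s$. The deck maps with $s\circ h=s$ form a group $\Gamma$, which is finite because the fibers of $\Phi$ are discrete and the leaves are compact. The map $\Phi$ embeds $\{s\in J\}/\Gamma$ in $B$. The group acts freely: a nontrivial element fixing a point would fix the geodesic normal to the leaf there, whereas $X$ has isolated singularities. Make the action linear on the middle leaf $\Sigma$ of this slab, as in Step 3. The normal exponential map on $\Sigma\times(-4,4)$ is equivariant, and the metric that it pulls back converges to $\bar g$. So $B$ contains a $\delta$-neck.

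In the remaining case each of the two intervals $J$ yields a deck map acting on $s$ by a nonzero translation or by a reflection about a point of $J$. If both are reflections, compose them. Either way, after inverting if necessary, we obtain a deck map with $s\circ h=s+a$ and $0<a<40$. Use $h$ to glue infinitely many copies of $\{0\le s\le a\}$ end to end. The result is a complete manifold $\tilde X\cong\Sp^3\times\RR$ with a local isometry to $X$. This map is the universal orbifold covering, so $X=\tilde X/G$. By Step 3, $G$ permutes the leaves and acts by isometries on the leaf space $\RR$. This action is proper and cocompact, so its quotient is a circle or an interval.

Choose a leaf which is not fixed by any element acting on $\RR$ as a reflection. As in the first case, its image is a space form in $X$. Splitting $X$ along it leaves one or two pieces. The orthogonal trajectories of the leaves identify each piece with $(\Sigma\times[-1,1])/\Gamma$, where $\Gamma$ is the stabilizer of a leaf $\Sigma$ and acts on the interval by $\pm1$. Make the action on $\Sigma$ linear. After attaching cones, the piece becomes $\Sp^4/\Gamma$ with $\Gamma\subset O(4)\times O(1)$. So $X$ is decomposable.

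Both cases contradict the choice of the sequence.
\end{proof}

\end{document}
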